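\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega_{\mathrm{mix}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Global mixing solutions]{Global Mixing Solutions of the Muskat Problem for Measurable Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-phase incompressible porous media equation in the plane has a global weak solution for every viscosity contrast and every measurable initial configuration that approaches a flat interface, or a single phase, at infinity. The solution is unique exactly when the datum is a stable equilibrium. Every other datum gives rise to infinitely many global mixing solutions. The subsolution is generated by a nonlocal diffusion, written in quasiconformal coordinates built from the pressure and the stream function. A De Giorgi argument shows that it is continuous almost everywhere.
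\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We consider two incompressible fluids of different densities and viscosities moving through a porous medium under gravity. In the presence of the Saffman--Taylor instability the interface problem is ill-posed, and convex integration provides weak solutions in which the fluids mix. Apart from the flat interface, these mixing solutions have been constructed for regular curves and for a short time. Here we remove the restrictions on the time, the regularity, the topology and the stability of the interface.

\subsection{Incompressible porous media equation}
We identify $\R^2$ with $\mathbb C$ and use the normalization of \cite{LM,Men}. The phase $\theta$, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{IPM}\tag{IPM}
\partial_t\theta+\nabla\cdot(\theta u)=0,\qquad \nabla\cdot u=0,\qquad (1+A\theta)u=-\nabla p-\theta i,\qquad |\theta|=1.
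\end{equation}
The denser fluid occupies $\{\theta=1\}$, and $A\in(-1,1)$ is the Atwood number of the viscosities.

\subsection{Initial data}
The datum is a measurable function $\theta^\circ:\R^2\to\{-1,1\}$. Our only hypothesis concerns infinity: for some $\theta_\infty\in\{\pm1,\pm\sgn x_2\}$ and some $\alpha>0$,
\begin{equation}\label{data}
\fint_{B_R}|\theta^\circ-\theta_\infty|\,dx=O(R^{-\alpha})\qquad\text{as }R\to\infty .
\end{equation}
For instance, $\theta^\circ$ may be arbitrary in a horizontal strip and constant on each side of it. This covers asymptotically flat interfaces, periodic interfaces and bubbles. We call $\theta^\circ$ a \emph{stable equilibrium} if it agrees almost everywhere with a constant or with $-\sgn(x_2-h)$ for some $h\in\R$.

\subsection{Background}
For regular interfaces with positive Saffman--Taylor function, the Muskat problem is locally well-posed \cite{CCG}. Global solutions are known under size restrictions, see e.g.\ \cite{CCGS}, whereas large interfaces may turn over and lose regularity \cite{CCFGL,CCFG}.

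Convex integration \cite{DLS} was first applied to \eqref{IPM} in \cite{CFG11}. The relaxation and the mixing solutions for the flat interface are due to Sz\'ekelyhidi \cite{Sz} for $A=0$ and to Mengual \cite{Men} for $|A|<1$. They are closely related to Otto's relaxation \cite{Otto}. For $A=0$, local mixing solutions exist for unstable graphs of class $H^5$ \cite{CCF} or $C^{3,\gamma}$ \cite{FS}, for certain non-horizontal stable graphs \cite{CCF,FS}, and for $H^6$ bubbles and turned interfaces \cite{CFM22}. For analytic graphs, Otto's macroscopic equation has a local entropy solution \cite{CFG}.

The closest result to ours is that of Luna-Velasco and Mengual \cite[Theorem 1.1]{LM}. For $|A|<1$, they construct infinitely many mixing solutions on a short interval $[0,T]$, provided that the interface is an asymptotically flat $H^5$ chord--arc curve with uniformly negative Saffman--Taylor function.

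For the Euler equations, global weak solutions exist for all $L^2$ data \cite{Wie}, and so do admissible ones \cite{DW}. The latter result uses the convexity of the relaxed constraint. The relaxation of \eqref{IPM} is not convex, and it leaves no freedom in the pure phases.

\subsection{Main result}
Weak solutions are required to be at rest at infinity, see Definition~\ref{d:weak}.

\begin{theorem}\label{thm:main}
Let $A\in(-1,1)$, and let $\theta^\circ:\R^2\to\{-1,1\}$ be measurable and satisfy \eqref{data}. Then \eqref{IPM} has a weak solution on $[0,\infty)\times\R^2$ with datum $\theta^\circ$. More precisely:
\begin{enumerate}
\item[(i)] If $\theta^\circ$ is a stable equilibrium, the only weak solution is $(\theta,u)=(\theta^\circ,0)$.
\item[(ii)] Otherwise, there are infinitely many global weak solutions that mix in a common open set $\Om$. For some $c,t_*>0$, we have $|\Om(t)|\ge ct$ for almost every $t\in(0,t_*)$.
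\item[(iii)] If $\theta_\infty=\sgn x_2$, then in addition $|\Om(t)|=\infty$ for almost every $t>0$.
\end{enumerate}
\end{theorem}

The data of \cite{LM} fall under (ii) and (iii). The theorem can be restarted at any time at which $|\theta|=1$ and \eqref{data} hold. Hence the solutions of \cite{LM,CFM22}, and classical solutions that reach a breakdown as in \cite{CCFG}, can be continued for all time.

Our solutions carry less structure than those of \cite{LM}. We do not describe the shape of $\Om$, we obtain $|\theta(t)|=1$ for almost every rather than every $t$, and the velocity lies in $L^2_\loc$ rather than in $L^\infty$. Bounded velocities are impossible in this generality: for $A=0$, the velocity induced by a square bubble is unbounded at the corners.

\subsection{Organization of the paper}
\begin{description}
\item[Section~\ref{s2}] Defines the notions of solution and states the $h$-principle.
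\item[Section~\ref{s3}] Explains the construction and the origin of its ingredients.
\item[Section~\ref{s4}] Defines the macroscopic fields as functions of the phase.
\item[Section~\ref{s5}] Solves the resulting evolution equation for all time.
\item[Section~\ref{s6}] Shows that this solution is continuous almost everywhere.
\item[Section~\ref{s7}] Proves Theorem~\ref{thm:main}.
\item[Section~\ref{s8}] Proves three time-independent estimates used along the way.
\item[Appendix~\ref{sA}] Proves the $h$-principle.
\end{description}

\subsection{Notation}
\begin{itemize}
\item We write $v^\perp=iv$ and $\nabla^\perp=i\nabla$. Juxtaposition is the complex product, $v^*$ is the conjugate, and $v\cdot v'$ is the scalar product.
\item $B_r(x)$ is a disc in $\R^2$, and $B_r=B_r(0)$. The time slices of $\Omega\subset\R\times\R^2$ are denoted by $\Omega(t)$.
\item To a state $z=(\theta,u,m)\in\R\times\R^2\times\R^2$ we associate
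\[
F=1-\theta^2,\qquad f=u+Am+\theta i,\qquad w=Au+i,\qquad E=Af+i .
\]
\end{itemize}

\section{H-principle and mixing solutions}\label{s2}

The linear part of \eqref{IPM} is
\begin{equation}\label{mIPM}\tag{mIPM}
\partial_t\theta+\nabla\cdot m=0,\qquad \nabla\cdot u=0,\qquad \nabla^\perp\cdot f=0 .
\end{equation}
It is understood in distributions, with the initial datum included in the weak form of the first equation. If $|\theta|\le1$ and $m\in L^\infty_\loc([0,\infty);L^2_\loc)$, then $\theta$ has a representative in $C([0,\infty);L^\infty_{w^*})$ with $\theta(0)=\theta^\circ$. We always use this representative. Since $|\theta^\circ|=1$, the datum is then attained strongly in $L^1_\loc$.

\begin{definition}[Weak and mixing solutions]\label{d:weak}
A pair $(\theta,u)$ is a \emph{weak solution} if $|\theta|=1$ almost everywhere, $(\theta,u,\theta u)$ solves \eqref{mIPM}, and for every $T>0$ there are $C,\gamma>0$ such that
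\begin{equation}\label{rest}
\esssup_{0<t<T}\fint_{B_R}|u(t)|^2\,dx\le CR^{-\gamma}\qquad\text{for all }R\ge1 .
\end{equation}
It \emph{mixes} in an open set $\Om\subset(0,\infty)\times\R^2$ if
\[
\int_B(1-\theta(t))\,dx\int_B(1+\theta(t))\,dx>0
\]
for every $t>0$ and every disc $B\subset\Om(t)$.
\end{definition}

Condition \eqref{rest} rules out a flow imposed from infinity. The mixing property is that of \cite{CCF,CFM19}. The relaxed set $\mathcal O$ of \cite{Sz,Men} is given by $|2(1-A\theta)(m-\theta u)+Fw|<F|w|$. Equivalently, $z\in\mathcal O$ if and only if
\begin{equation}\label{O}
|\theta|<1,\qquad w\ne0,\qquad m=\theta u-F\zeta w\quad\text{with}\quad (1-A\theta)|\zeta|^2<\operatorname{Re}\zeta .
\end{equation}
In particular, $|m-\theta u|\le CF(1+|u|)$ on $\mathcal O$.

\begin{definition}[Strict subsolution]\label{d:sub}
A solution $\bar z=(\bar\theta,\bar u,\bar m)$ of \eqref{mIPM} is a \emph{strict subsolution} with respect to an open set $\Om\subset(0,\infty)\times\R^2$ if:
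\begin{enumerate}
\item[(a)] $|\bar\theta|=1$ and $\bar m=\bar\theta\bar u$ almost everywhere outside $\Om$;
\item[(b)] in $\Om$, $\bar z$ takes values in $\mathcal O$, $\bar\theta$ is continuous, and $\bar z$ is continuous at almost every point;
\item[(c)] \eqref{rest} holds with $|\bar u|^2+1-\bar\theta^2$ in place of $|u|^2$.
\end{enumerate}
\end{definition}

If $\Om$ is empty, $(\bar\theta,\bar u)$ is already a weak solution. Otherwise we use the following variant of the $h$-principles of \cite{Sz,Men}. Since $\bar z$ need not be bounded or continuous, we prove it in Appendix~\ref{sA}.

\begin{theorem}[$h$-principle]\label{thm:h}
If there is a strict subsolution with datum $\theta^\circ$ and $\Om\neq\varnothing$, then there are infinitely many weak solutions with datum $\theta^\circ$ that mix in $\Om$.
\end{theorem}

We shall use that, for any scalar distributions $\phi$ and $g$,
\begin{equation}\label{P}
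\mathcal P(\phi,g):=\bigl(\Delta\phi,\ -\nabla^\perp(\partial_1\phi+Ag),\ -\nabla\partial_t\phi+\nabla^\perp g\bigr)
\end{equation}
solves \eqref{mIPM}, with $f=\nabla(\partial_2\phi-A\partial_t\phi)$.

\section{Sketch of the proof}\label{s3}

\subsection{Equal viscosities}
We make no ansatz for the mixing zone. As in \cite{CFG}, we solve a macroscopic equation whose flux satisfies the relaxed constraint by construction. Our aim is to choose this equation so that its solutions are compact.

By \eqref{O}, the factor $\zeta$ may range over a fixed disc. We can therefore add to it a small multiple of $k*\theta$, where $k$ is an integrable vector kernel, and $\nabla\cdot(k*\theta)$ can be a diffusion of any order $s<1$. Fluxes of the form $F\,k*\theta$ appear in \cite{GL}, and a fractional heat flow was used to produce Euler subsolutions in \cite{Wie}.

The diffusion yields a Besov estimate, and hence a global solution. It is supercritical, but the loss at scale $r$ is only $r^{C(1-s)}$. For $s$ close to $1$, the Besov estimate compensates this loss at almost every point. A De Giorgi iteration in the spirit of \cite{CV,CSV} then gives continuity at those points.

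\subsection{The viscosity jump}
For $A\ne0$, the set $\mathcal O$ collapses where $w=0$. This is the pinch singularity found in \cite{Men}. We deal with it by changing coordinates. The fields $E$ and $w^\perp$ are gradients, and their potentials form a quasiconformal map $y$, as is classical for planar conductivity equations \cite[Chapter 16]{AIM}. The Jacobian of $y$ is comparable to $|w|^2$, so $w\neq0$ almost everywhere. In the coordinates $y$, the admissible fluxes again contain $F$ times a fixed disc, and this is where we write the diffusion.

Two new difficulties appear. First, the coordinates depend on the flux, which is therefore defined implicitly. We show that it is a continuous function of $\theta$. Second, $y$ has large distortion when $|A|$ is close to $1$. In the De Giorgi iteration, however, large distortion only occurs on the set that is being shown to be empty. Lemma~\ref{l:dist} takes advantage of this.

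\subsection{Passing to a strict subsolution}
Near a point where $\theta$ is continuous, the velocity may still be unbounded. Its mean oscillation is nevertheless small compared with the mean of $w$. This allows us to mollify without leaving $\mathcal O$, at a scale that vanishes on the boundary of a small ball. A mollification at variable scale also plays a central role in \cite{DW}.

\section{The subsolution}\label{s4}

In this section time is fixed, and we define $u$ and $m$ as functions of $\theta$.

\subsection{The phase}
We may assume that $\alpha\le\frac12$ in \eqref{data}. For $L\ge1$, let $\mathcal X_L$ be the set of measurable $\theta:\R^2\to[-1,1]$ such that
\[
\fint_{B_R}|\theta-\theta_\infty|\,dx\le (L/R)^\alpha\qquad\text{for all }R\ge L .
\]
This set is convex and weakly-$*$ closed. We give it the topology of $L^1_\loc$.

\subsection{The momentum}
Consider the open disc $\mathcal D=\{\Gamma\in\R^2:10|\Gamma|^2<\Gamma_1\}$. For $|\theta|\le1$ and $\Gamma\in\mathcal D$, set
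\begin{equation}\label{m}
M=\frac{1+A\theta-A^2F\Gamma_1}{1+iA^2F\Gamma_2},\qquad \zeta=\Gamma_1+iM\Gamma_2,\qquad m=\theta u-F\zeta w .
\end{equation}
Since $F\le2(1+A\theta)$ and $|\Gamma|<\frac1{10}$, we have
\begin{equation}\label{ell}
|M|\le2,\qquad \operatorname{Re}M\ge\tfrac12(1-|A|),
\end{equation}
and $\Gamma_2\operatorname{Im}M\le0$. Hence $|\zeta|^2\le5|\Gamma|^2$ and
\begin{equation}\label{hull}
(1-A\theta)|\zeta|^2\le10|\Gamma|^2<\Gamma_1\le\operatorname{Re}\zeta .
\end{equation}
Moreover $M=1+A\theta-A^2F\zeta$, which gives
\begin{equation}\label{EM}
f=Mu+(\theta-AF\zeta)i,\qquad E=Mw,\qquad m=\theta u-F(\Gamma_1w+\Gamma_2E^\perp).
\end{equation}

\subsection{The velocity}
Let $\theta\in\mathcal X_L$, and let $\Gamma:\R^2\to\mathcal D$ be measurable. Since $\theta_\infty i$ is curl-free, the last two equations of \eqref{mIPM} become
\begin{equation}\label{darcy}
\nabla\cdot u=0,\qquad\nabla^\perp\cdot(Mu+h)=0,
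\end{equation}
with $h=(\theta-\theta_\infty-AF\zeta)i$. For the stream function, $u=\nabla^\perp\psi$, this is the uniformly elliptic equation $\nabla\cdot(M\nabla\psi-ih)=0$. Put $M_\infty=1+A\theta_\infty$. Both $|h|$ and $|M-M_\infty|$ are at most $2|\theta-\theta_\infty|$. By Lemma~\ref{l:darcy}, there is a unique solution with
\begin{equation}\label{udecay}
\fint_{B_R}|u|^2\,dx\le C(A,\alpha)(L/R)^\alpha\qquad\text{for }R\ge L .
\end{equation}
We also have the interior estimate of Meyers \cite{Mey}: for some $p_0=p_0(A)>2$, solutions of \eqref{darcy} in $B_{2R}$ satisfy
\begin{equation}\label{meyers}
\Bigl(\fint_{B_R}|u|^{p_0}\Bigr)^{1/p_0}\le C\Bigl(\fint_{B_{2R}}|u|^2\Bigr)^{1/2}+C\|h\|_\infty .
\end{equation}

\subsection{The coordinates}
Define $y=y_1+iy_2$ by
\[
\nabla y_1=E,\qquad\nabla y_2=w^\perp,\qquad y(0)=0 .
\]
Its Jacobian is $J=E\cdot w=|w|^2\operatorname{Re}M$. Since $2\bar\partial y=E-w$ and $2(\partial y)^*=E+w$,
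\begin{equation}\label{belt}
\bar\partial y=\nu\,(\partial y)^*,\qquad \nu=\frac{M-1}{M+1}.
\end{equation}
By \eqref{ell}, we may fix $K=K(A)\ge3$ such that $|\nu|\le\frac{K-1}{K+1}$.

\begin{lemma}\label{l:y}
The map $y$ is a $K$-quasiconformal homeomorphism of the plane. For fixed $L$, the map $(\theta,\Gamma)\mapsto(u,m,\nabla y)$ is continuous from $L^1_\loc$ to $L^2_\loc$.
\end{lemma}

\begin{proof}
By \eqref{belt}, $y$ is $K$-quasiregular. By \eqref{udecay} and \eqref{meyers}, $y(Rx)/R$ converges locally uniformly, as $R\to\infty$, to the orientation-preserving bi-Lipschitz map $(\int_0^{x_2}M_\infty,-x_1)$. Thus the degree of $y$ on $B_R$ at any given point is $1$ for large $R$. A nonconstant quasiregular map is discrete and has positive local index, so $y$ is bijective.

Let $(\theta_j,\Gamma_j)\to(\theta,\Gamma)$. Every weak limit of $u_j$ solves \eqref{darcy} and satisfies \eqref{udecay}, so it equals $u$. The stream functions, normalized by their mean on $B_1$, converge in $L^2_\loc$, and
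\[
\nabla\cdot\bigl(M_j\nabla(\psi_j-\psi)\bigr)=\nabla\cdot\bigl((M-M_j)\nabla\psi+i(h_j-h)\bigr).
\]
Caccioppoli's inequality gives $u_j\to u$ in $L^2_\loc$. The rest follows from \eqref{EM}.
\end{proof}

We use the following properties of $K$-quasiconformal maps of the plane, see \cite[Chapters 3 and 13]{AIM}. The constants depend only on $K$.
\begin{enumerate}
\item[(Q1)] The inverse is $K$-quasiconformal, $J>0$ almost everywhere, and $dy=J\,dx$. Composition with $y^{-1}$ preserves $H^1_\loc$, and $|\nabla_yg|^2J\le K|\nabla g|^2$.
\item[(Q2)] If $|a-x|\le\tau|b-x|$, then $|y(a)-y(x)|\le C\max(\tau^K,\tau^{1/K})|y(b)-y(x)|$. In particular, $|y(B)|$ is comparable to $(\diam y(B))^2$ for discs $B$, and the maps with $y(0)=0$ and $|y(B_1)|=1$ form a compact family.
\item[(Q3)] (Astala \cite{Ast}) For every disc $B$ and every measurable $S\subset B$,
\[
C^{-1}\Bigl(\frac{|S|}{|B|}\Bigr)^K\le\frac{|y(S)|}{|y(B)|}\le C\Bigl(\frac{|S|}{|B|}\Bigr)^{1/K}.
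\]
Applied to the sublevel sets of $J$, this gives $\fint_BJ^{-q}\le C(\fint_BJ)^{-q}$ for $0<q\le1/K$.
\end{enumerate}
Here and below, functions of $x$ are also regarded as functions of $y$. The chain rule reads
\begin{equation}\label{chain}
J\,\nabla_yg=(w\cdot\nabla g,\ E^\perp\cdot\nabla g).
\end{equation}
By \eqref{udecay}, $|y(B_R)|$ is comparable to $R^2$ for $R\ge CL$. Hence, for $x\in B_R$, $r\le1$ and $S\subset B_R$,
\begin{equation}\label{unif}
\diam y(B_r(x))\le Cr^{1/K},\qquad |y(S)|\ge c|S|^K,\qquad\int_{B_R}J^{-1/K}dx\le C,
\end{equation}
with constants that depend only on $A,\alpha,L$ and $R$.

\subsection{The diffusion}
Fix the exponents
\begin{equation}\label{exps}
\eps=\frac1{4K(2K+1)},\qquad \varsigma=\frac{\eps^3}{8(K+2)},\qquad s=1-\varsigma .
\end{equation}
Let $\chi(x)=e^{-|x|^2}$ and $k(v)=v|v|^{-2}(|v|^{-s}-1)_+$, so that $k\in L^1(\R^2)$. Define
\[
\mathcal K[\theta,y](x):=\bigl(k*(\theta\circ y^{-1})\bigr)(y(x))=\int k\bigl(y(x)-y(x')\bigr)\theta(x')J(x')\,dx' .
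\]
Let $\xi:\R^2\to\mathcal D$ be smooth and equal to a constant $(\xi_\infty,0)$ outside a compact set. It will be chosen in Section~\ref{s:open}. We close the system by requiring
\begin{equation}\label{feedback}
\Gamma=\xi-\kappa\chi\,\mathcal K[\theta,y].
\end{equation}

\begin{proposition}\label{p:feedback}
Let $\kappa>0$ be sufficiently small in terms of $A$ and $\xi$. For every $L$ and every $\theta\in\mathcal X_L$, equation \eqref{feedback} has exactly one solution $\Gamma:\R^2\to\mathcal D$. It is continuous in $x$, locally uniformly with respect to $\theta\in\mathcal X_L$. The map $\theta\mapsto(\Gamma;u,m,\nabla y)$ is continuous from $\mathcal X_L$ to $C_\loc\times L^2_\loc$.
\end{proposition}

\begin{proof}
For small $\kappa$, the continuous functions $\Gamma$ with $|\Gamma-\xi|\le\kappa\|k\|_1\chi$ take values in $\mathcal D$. They form a closed convex subset of $C_\loc$, which the right-hand side of \eqref{feedback} maps into itself. Since $k\in L^1$, the image is equicontinuous by \eqref{unif}. The right-hand side is also continuous in $(\theta,\Gamma)$. This follows from Lemma~\ref{l:y}, after approximating $k$ in $L^1$ by continuous kernels with compact support. The Schauder--Tychonoff theorem gives a solution.

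Let $\Gamma$ and $\tilde\Gamma$ be two solutions. Then $\tilde w-w=A(\tilde u-u)$ solves \eqref{darcy} with coefficient $\tilde M$ and with $h=(\tilde M-M)w$. This $h$ is in $L^2$ because of the weight $\chi$. Lemmas~\ref{l:darcy} and~\ref{l:lip} give
\[
\|\nabla\tilde y-\nabla y\|_2^2\le C\int|\tilde\Gamma-\Gamma|^2J\,dx\le C\kappa^2\|\nabla\tilde y-\nabla y\|_2^2,\qquad C=C(A),
\]
where the integral is finite. For small $\kappa$ we get $\tilde y=y$, and hence $\tilde\Gamma=\Gamma$. Continuity in $\theta$ follows from equicontinuity and uniqueness.
\end{proof}

From now on, $\Gamma,u,m$ and $y$ denote these functions of $\theta$.

\section{Macroscopic dynamics}\label{s5}

We now solve
\begin{equation}\label{macro}
\partial_t\theta+\nabla\cdot m[\theta]=0,\qquad\theta(0)=\theta^\circ .
\end{equation}
We work on the interval $[0,1]$ and allow any $\theta^\circ\in\mathcal X_{L_0}$, so that the construction can be iterated.

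\subsection{Viscous approximation}

\begin{lemma}\label{l:visc}
There is $L=L(A,\alpha,L_0)$ with the following property. For every $n\ge1$, the problem
\[
\partial_t\theta+\nabla\cdot m[\theta]=\tfrac1n\Delta\theta\quad\text{in }(0,1)\times B_n,\qquad\theta(0)=\theta^\circ\quad\text{in }B_n,
\]
has a solution in $L^2_tH^1_0(B_n)\cap H^1_tH^{-1}(B_n)$ with $\theta(t)\in\mathcal X_L$. Here $\theta$ is extended by $\theta_\infty$ outside $B_n$.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset L^2((0,1)\times B_n)$ be the closed convex set of those $\vartheta$ whose extension lies in $\mathcal X_L$ for almost every $t$. Given $\vartheta\in\mathcal C$, compute $u$ and $\zeta w$ from $\vartheta$, and solve
\[
\partial_t\theta+\nabla\cdot\bigl(\hat\theta u-(1-\hat\theta^2)\zeta w\bigr)=\tfrac1n\Delta\theta
\]
with the above initial and boundary data. Here $\hat\theta$ is the truncation of $\theta$ to $[-1,1]$. The flux is a bounded Lipschitz function of $\theta$, with coefficients in $L^\infty_tL^{p_0}_x$. Galerkin's method gives a solution in the stated space, with bounds independent of $\vartheta$. Since $p_0>2$, it is unique by the Gagliardo--Nirenberg and Gronwall inequalities. Testing with $(\pm\theta-1)_+$ and using $\nabla\cdot u=0$ gives $|\theta|\le1$.

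Let $R\ge L$. Choose $0\le\varphi\le1$, compactly supported in $B_{2R}\cap B_n\setminus\{x_2=0\}$, such that $|\nabla\varphi|+|\Delta\varphi|\le CR^{-1/2}$ and $\varphi=1$ on $B_R\cap B_n$ outside a set of area $CR^{3/2}$. We test with the smooth function $\theta_\infty\varphi$. Since $|\theta-\theta_\infty|=1-\theta_\infty\theta$, estimate \eqref{udecay} gives
\[
\fint_{B_R}|\theta(t)-\theta_\infty|\le4(L_0/R)^\alpha+C(A,\alpha)R^{-1/2}.
\]
Thus $\theta\in\mathcal C$ if $L^\alpha=4L_0^\alpha+C(A,\alpha)$. The map $\vartheta\mapsto\theta$ is compact by the Aubin--Lions lemma. It is continuous by Proposition~\ref{p:feedback} and uniqueness. Schauder's theorem concludes the proof.
\end{proof}

\subsection{Entropy inequalities}
For functions of $y$, set
\[
\mathcal B(g,\vartheta)=\frac s2\iint_{|y-y'|<1}\frac{(g(y)-g(y'))(\vartheta(y)-\vartheta(y'))}{|y-y'|^{2+s}}\,dy\,dy',\qquad\mathcal B(g)=\mathcal B(g,g).
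\]
Integrating by parts along rays, $(k*\nabla g)(y)=s\int_{|v|<1}(g(y)-g(y-v))|v|^{-2-s}dv$. Hence, for bounded $\vartheta$ and compactly supported $g\in H^1$,
\begin{equation}\label{kB}
\int(k*\vartheta)\cdot\nabla_yg\,dy=-\mathcal B(g,\vartheta).
\end{equation}

Let $I$ be a closed interval that meets $[-1,1]$. Put $\eta(\theta)=\frac12\dist(\theta,I)^2$, and define $\beta(\theta)$ by $\beta'=F\eta''$ and $\beta=0$ on $I$. On $[-1,1]$, the function $\beta$ is nondecreasing and $1$-Lipschitz. Let $\varphi(t,x)\in[0,1]$ be smooth and compactly supported in $x$. At each time, set
\[
S=\{x\in\supp\varphi(t):\theta\notin I\},\qquad N(y)=\int_{|v|<1}\frac{|(\chi\varphi)(y+v)-(\chi\varphi)(y)|}{|v|^{2+s}}\,dv .
\]

\begin{lemma}\label{l:entropy}
For large $n$, the solutions of Lemma~\ref{l:visc} satisfy
\begin{equation}\label{entropy}
\begin{aligned}
\frac d{dt}\int\varphi\eta\,dx+\frac\kappa2\mathcal B(\chi\varphi\beta)
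&\le\int\eta\,\bigl(\partial_t\varphi+u\cdot\nabla\varphi+\tfrac1n\Delta\varphi\bigr)dx\\
&\quad+\int\bigl(\varphi\beta\,\nabla_y\cdot\xi+(\beta-F\eta')\,\xi\cdot\nabla_y\varphi\bigr)dy+C(s)\kappa\mathcal R,
\end{aligned}
\end{equation}
where $\mathcal R=\int_{y(S)}(\chi|\nabla_y\varphi|+|\nabla_y\chi|+N)\,dy$. Moreover,
\begin{equation}\label{R1}
\mathcal R\le C(A,\alpha,L)(1+\|\nabla\varphi\|_\infty).
\end{equation}
If $\varphi(t)$ is supported in a disc $B$ of radius $r$, then
\begin{equation}\label{R2}
\mathcal R+\int_{y(S)}(|\nabla_y\varphi|+|\nabla_y\xi|)\,dy\le Cr(1+\|\nabla\varphi\|_\infty)\,|y(S)|^{1/2}\bigl(|S|/r^2\bigr)^{2\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Test the equation with $\varphi\eta'(\theta)$. The transport and viscous terms are bounded by the first integral on the right of \eqref{entropy}. By \eqref{EM} and \eqref{chain}, the remaining term is
\[
-\int F\,\Gamma\cdot\nabla_y(\varphi\eta')\,dy=-\int\Gamma\cdot\nabla_y(\varphi\beta)\,dy+\int(\beta-F\eta')\,\Gamma\cdot\nabla_y\varphi\,dy .
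\]
Insert \eqref{feedback}. The contribution of $\xi$ is the second integral in \eqref{entropy}. By \eqref{kB}, the contribution of $\mathcal K$ is at most $-\kappa\mathcal B(\chi\varphi\beta,\theta)+C\kappa\mathcal R$.

Write $\omega=\chi\varphi$, and label the values at two points by $1$ and $2$ so that $|\beta_2|\le|\beta_1|$. Since $\omega_1\beta_1-\omega_2\beta_2=\omega_1(\beta_1-\beta_2)+(\omega_1-\omega_2)\beta_2$ and $(\beta_1-\beta_2)(\theta_1-\theta_2)\ge(\beta_1-\beta_2)^2$, we have
\[
(\omega_1\beta_1-\omega_2\beta_2)(\theta_1-\theta_2)\ge\tfrac12(\omega_1\beta_1-\omega_2\beta_2)^2-4|\omega_1-\omega_2||\beta_2| .
\]
The last term vanishes unless one of the two points lies in $y(S)$. This proves \eqref{entropy}.

Since $s<1$, Minkowski's inequality gives $\|N\|_{L^p(dy)}\le C\|\nabla_y\omega\|_{L^p(dy)}$ for all $p\geq1$. With $p=1$ we obtain $\mathcal R\le C\int(\chi|\nabla\varphi|+|\nabla\chi|)|w|\,dx$, and \eqref{R1} follows from \eqref{udecay}.

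For the gradient terms in \eqref{R2}, use
\[
\int_{y(S)}|\nabla_yg|\,dy\le C\|\nabla g\|_\infty\int_SJ^{1/2}dx\le C\|\nabla g\|_\infty|S|^{1/2}|y(S)|^{1/2}.
\]
For $N$, take $p=2+1/K$. By (Q3),
\[
\|\nabla_y\omega\|_{L^p(dy)}^p\le C\|\nabla\omega\|_\infty^p\int_BJ^{1-p/2}dx\le C(r\|\nabla\omega\|_\infty)^p|y(B)|^{1-p/2}.
\]
H\"older's inequality then gives
\[
\int_{y(S)}N\,dy\le Cr\|\nabla\omega\|_\infty|y(S)|^{1/2}\bigl(|y(S)|/|y(B)|\bigr)^{\frac12-\frac1p}.
\]
We conclude by (Q3), since $\frac1K(\frac12-\frac1p)=2\eps$.
\end{proof}

\subsection{The inviscid limit}
Set $V=-i/A$ if $A\ne0$, and $V=0$ if $A=0$. For $A\neq0$ we have $u-V=w/A$.

\begin{proposition}\label{p:limit}
Equation \eqref{macro} has a solution on $[0,1]$, with $\theta(t)\in\mathcal X_L$ for all $t$, that has the following properties. The differential inequalities hold in distributions.
\begin{enumerate}
\item[(a)] On compact subsets of $(0,1)\times\R^2$, $\|\theta(\cdot+h)-\theta\|_{L^1}\le C|h|^{\eps/2}$ for small $h\in\R^3$.
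\item[(b)] Let $\partial_t\varphi+V\cdot\nabla\varphi=0$, and let $\varphi(t)$ be supported in a disc $B(t)\subset B_R$ of radius $r$ that moves with velocity $V$. Put $S=\{x\in B(t):\theta\notin\operatorname{int}I\}$. If $r\le r_*$, then
\[
\frac d{dt}\int\varphi\eta\,dx+c\|\varphi\beta\|^2_{L^{4/(2-s)}(dy)}\le Cr^s(1+\|\nabla\varphi\|_\infty)\,|y(S)|^{1/2}\bigl(|S|/r^2\bigr)^{2\eps}.
\]
The constants $c,C,r_*>0$ may depend on $R$, but not on $I$, $\varphi$ or $r$.
\item[(c)] If $\varphi$ does not depend on time, then
\[
\frac12\frac d{dt}\int\varphi F\,dx\ge\mathcal S_\varphi[\theta(t)]-C(A,\alpha,L)\,\kappa\,(1+\|\nabla\varphi\|_\infty),
\]
where
\[
\mathcal S_\varphi[\theta]=\frac12\int Fu\cdot\nabla\varphi\,dx-\int\Bigl(\varphi\bigl(\theta-\tfrac13\theta^3\bigr)\nabla_y\cdot\xi+\tfrac23\theta^3\,\xi\cdot\nabla_y\varphi\Bigr)dy .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (a) for the viscous solutions, uniformly in large $n$. Take $I=\{0\}$, so that $\beta=\theta-\theta^3/3$, and take $\varphi=1$ on $B_{R+1}$. By Lemma~\ref{l:entropy}, $g=\chi\varphi\beta$ satisfies $\int_0^1\mathcal B(g)\,dt\le C$.

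Let $r$ be small, $x\in B_R$ and $x'\in B_r(x)$. Put $J_r(x)=\fint_{B_r(x)}J$ and $W=J(x)J(x')/J_r(x)$. By (Q2), \eqref{unif} and $s\ge\frac12$, we have $|y(x)-y(x')|<1$ and
\[
|y(x)-y(x')|^{2+s}\le Cr^{2+\frac1{2K}}J_r(x).
\]
Write $\langle\cdot\rangle=\int_0^1\int_{B_R}\fint_{B_r(x)}\cdot\,dx'dx\,dt$. The last bound, (Q3) and \eqref{unif} give
\[
\bigl\langle|g(x)-g(x')|^2W\bigr\rangle\le Cr^{\frac1{2K}},\qquad\bigl\langle W^{-1/K}\bigr\rangle\le C .
\]
By H\"older's inequality, $\langle|g(x)-g(x')|^{2/(K+1)}\rangle\le Cr^{2\eps}$. Now $|\theta(x)-\theta(x')|^2\le C(|g(x)-g(x')|+r)$ and $K\ge3$, so $\langle|\theta(x)-\theta(x')|\rangle\le Cr^{2\eps}$.

Thus $\theta$ is within $Cr^{2\eps}$ of its spatial mollification at scale $r$ in $L^1((0,1)\times B_R)$. By the equation, the space-time gradient of this mollification is $O(r^{-2})$ in $L^1$. The choice $r=|h|^{1/4}$ gives (a).

A subsequence therefore converges almost everywhere to some $\theta$. By Proposition~\ref{p:feedback}, the fields $u,m,\nabla y$ converge in $L^2_\loc(\R^2)$ for almost every $t$, with uniform bounds. Hence $\theta$ solves \eqref{macro} and satisfies (a). By weak-$*$ continuity, $\theta(t)\in\mathcal X_L$ for every $t$. In view of \eqref{chain}, we may pass to the limit in \eqref{entropy} and \eqref{R1} with $I=\{0\}$. This gives (c).

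For (b), choose $r_*\le1$ so that $\diam y(B(t))\le\frac12$. Then the part of $\mathcal B(\chi\varphi\beta)$ with $|y-y'|>\frac12$ controls the square of the $L^2(dy)$ norm. Hence $\mathcal B(\chi\varphi\beta)$ controls the square of the $\dot H^{s/2}$ norm, and Sobolev's inequality gives
\[
\mathcal B(\chi\varphi\beta)\ge c\|\varphi\beta\|^2_{L^{4/(2-s)}(dy)}.
\]
The transport term is at most $2\|\nabla\varphi\|_\infty\int_S|u-V|\,dx$. If $A\ne0$, this integral is at most $C|S|^{1/2}|y(S)|^{1/2}$. If $A=0$, then $y$ is a rotation and $\Delta\psi=-\partial_1\theta$. In that case $u$ is bounded in every $L^p_\loc$ with $p<\infty$, and the integral is at most $C|S|^{(1+s)/2}$. Together with \eqref{R2}, this proves (b) for the viscous solutions, up to an error $O(1/n)$. Since $S$ is defined by a closed condition on $\theta$, the quantities $|S|$ and $|y(S)|$ are upper semicontinuous along the subsequence. So (b) passes to the limit.
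\end{proof}

We restart at $t=1,2,\dots$ with the same $\xi$ and $\kappa$. This gives a global solution $\theta$ of \eqref{macro}, and $z=(\theta,u,m)$ is defined for every $t\ge0$. Proposition~\ref{p:limit} holds on each interval $[j,j+1]$, with $L$ depending on $j$.

\section{Partial regularity}\label{s6}

\subsection{The phase}

\begin{proposition}\label{p:DG}
For almost every $(t_0,x_0)$ and every $\delta>0$, we have $|\theta-\theta(t_0,x_0)|\le\delta$ almost everywhere in a neighborhood of $(t_0,x_0)$.
\end{proposition}

\begin{proof}
Write $\theta_0=\theta(t_0,x_0)$ and $J_0=J(t_0,x_0)$. Summing Proposition~\ref{p:limit}(a) over dyadic radii, we see that almost every $(t_0,x_0)$ satisfies
\begin{equation}\label{rate}
\fint_{|(t,x)-(t_0,x_0)|<r}|\theta-\theta_0|\,dx\,dt=O(r^{\eps/4})\qquad\text{as }r\to0 .
\end{equation}
We may also assume that $t_0$ is not an integer, that $(t_0,x_0)$ is a Lebesgue point of $J$, and that $J_0>0$. Let $\delta$ be small in terms of $A$. The constants below may depend on $\delta$ and on the point, but not on $n$ or on the small radius $r$.

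\emph{Step 1: the energy inequality.}
Let $D_n(t)$ be the disc with center $x_0+(t-t_0)V$ and radius $(1+2^{-n})r/2$, for $0\le n\le\infty$. Put $\delta_n=(1-2^{-n-1})\delta$, $b=(1+\varsigma)/2$ and
\[
S_n(t)=\{x\in D_n(t):|\theta-\theta_0|\ge\delta_n\},\qquad a_n=|S_n|/r^2,\qquad\sigma_n=|y(S_n)|/r^2 .
\]
Apply Proposition~\ref{p:limit}(b) with $I=[\theta_0-\delta_n,\theta_0+\delta_n]$ and with a cutoff $\varphi$ between $D_{n+1}$ and $D_n$. On $S_{n+1}$, both $\eta$ and $|\beta|$ are at least $c4^{-n}$. Hence $e_n=r^{-2}\int\varphi\eta\,dx$ satisfies
\begin{equation}\label{en}
c4^{-n}a_{n+1}\le e_n\le2a_n,\qquad re_n'+c16^{-n}r^{\varsigma}\sigma_{n+1}^b\le C2^nr^{-\varsigma}\sigma_n^{1/2}a_n^{2\eps}.
\end{equation}

We let the time cutoff vary only at times when $y$ is not degenerate. Set
\[
\mathcal T=\{t\in(t_0-r,t_0-r/2):|y(D_\infty(t))|\ge J_0r^2/2\}.
\]
By the Lebesgue point property, $|\mathcal T|\ge r/4$ for small $r$. Choose $t_0-r=\tau_0<\tau_1<\dots\le t_0-r/2$ with $|\mathcal T\cap(\tau_n,\tau_{n+1})|=2^{-n}r/8$. Define
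\[
T_n=(\tau_n,t_0+r),\qquad Y_n=\esssup_{T_n}a_n+\frac1r\int_{T_n}\sigma_n^b\,dt .
\]
Multiply \eqref{en} by the function that increases from $0$ to $1$ with derivative $2^{n+3}r^{-1}1_{\mathcal T\cap(\tau_n,\tau_{n+1})}$. Integration gives
\begin{equation}\label{Yn}
Y_{n+1}\le C^{n+1}r^{-2\varsigma}\,\frac1r\int_{T_n}\bigl(1_{\mathcal T}\,a_n+\sigma_n^{1/2}a_n^{2\eps}\bigr)dt .
\end{equation}

\emph{Step 2: the nonlinear gain.}
By \eqref{unif}, $\sigma_n\ge cr^{2K}a_n^K$. Since $K\varsigma\le2\eps$,
\begin{equation}\label{gain1}
\sigma_n^{1/2}a_n^{2\eps}\le Cr^{-K\varsigma}\sigma_n^b\,a_n^{\eps}.
\end{equation}
Now let $t\in\mathcal T$ and $n\ge1$. Let $\nu_0$ be the value of $\nu$ determined by $\theta_0$ and $\Gamma(t,x_0)$. By \eqref{belt}, the map $\tilde y=y-\nu_0y^*$ satisfies
\begin{equation}\label{ytilde}
\bar\partial\tilde y=(\nu-\nu_0)(\partial y)^*,\qquad\partial\tilde y=(1-\nu_0\nu^*)\,\partial y .
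\end{equation}
It is $K^2$-quasiconformal, and its Jacobian is a constant multiple of $J$. The functions $\Gamma(t,\cdot)$ are equicontinuous. So, for small $\delta$ and $r$, the distortion of $\tilde y$ is at most $4/3$ on $D_{n-1}\setminus S_{n-1}$. Lemma~\ref{l:dist} and the definition of $\mathcal T$ give $a_n\le C^n\sigma_{n-1}^{3/4}$. Since $4b/3\le3/4\le1-\eps$ and $a_n\le\pi$,
\begin{equation}\label{gain2}
a_n\le Ca_n^{4b/3}a_n^\eps\le C^n\sigma_{n-1}^b\,a_n^\eps\qquad\text{on }\mathcal T .
\end{equation}
Inserting \eqref{gain1} and \eqref{gain2} into \eqref{Yn} and using \eqref{exps}, we obtain
\begin{equation}\label{rec}
Y_{n+1}\le C^nr^{-\eps^3/8}\,Y_{n-1}^{1+\eps},\qquad n\ge1 .
\end{equation}

\emph{Step 3: the iteration.}
We have $r^{-1}\int_{T_0}\sigma_0\le C$, and $r^{-1}\int_{T_0}a_0\le Cr^{\eps/4}$ by \eqref{rate}. Thus \eqref{Yn} and H\"older's inequality give
\[
Y_1\le Cr^{\eps^2/2-2\varsigma}\le Cr^{\eps^2/4}.
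\]
By \eqref{rec}, the numbers $Z_j=r^{-\eps^2/8}Y_{2j+1}$ satisfy $Z_{j+1}\le C^{j+1}Z_j^{1+\eps}$, and $Z_0\le Cr^{\eps^2/8}$. For small $r$, this forces $Z_j\to0$. Hence $|\theta-\theta_0|\le\delta$ for almost every $(t,x)$ with $|t-t_0|<r/2$ and $x\in D_\infty(t)$.
\end{proof}

By weak-$*$ continuity, the bound of Proposition~\ref{p:DG} holds on every time slice of the neighborhood.

\begin{corollary}\label{c:time}
The map $t\mapsto(\Gamma(t);z(t))\in C_\loc\times L^2_\loc$ is continuous at almost every time.
\end{corollary}

\begin{proof}
For almost every $t_0$, Proposition~\ref{p:DG} applies at $(t_0,x)$ for almost every $x$. Take a compact set of such points $x$. By a finite covering, $|\theta(t)-\theta(t_0)|\le2\delta$ almost everywhere on this set when $t$ is close to $t_0$. Hence $\theta(t)\to\theta(t_0)$ in $L^1_\loc$, and Proposition~\ref{p:feedback} applies.
\end{proof}

\subsection{The velocity}
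We call $(t_0,x_0)$ \emph{regular} if Proposition~\ref{p:DG} holds there and $t_0$ is a time of continuity. Almost every point is regular. At a regular point, the functions $\theta,\zeta,\nu$ have essential limits $\theta_0,\zeta_0,\nu_0$, uniformly over time slices, and $(\theta_0,\zeta_0)$ satisfies \eqref{hull}. We write
\[
u_\ell(t,x)=\fint_{B_\ell(x)}u(t),\qquad w_\ell=Au_\ell+i .
\]

\begin{lemma}\label{l:flat}
Let $(t_0,x_0)$ be regular and $0<\delta\le\frac1{64}$. There are a neighborhood $U$ of this point and constants $c,C,\ell_*>0$ such that, for $(t,x)\in U$ and $\ell\le\ell_*$,
\[
\fint_{B_\ell(x)}|u(t)-u_\ell(t,x)|\le\delta|w_\ell(t,x)|,\qquad|w_\ell(t,x)|\ge c\,\ell^{1/8},\qquad\fint_{B_\ell(x)}|z(t)|\le C\ell^{-1/8}.
\]
\end{lemma}

\begin{proof}
Let $A=0$, so that $|w_\ell|=1$. In a small disc $B$ around $x_0$, the velocity is the sum of a Calder\'on--Zygmund transform of $(\theta-\theta_0)1_B$ and a harmonic field. For $t$ near $t_0$, the first is small in BMO and the second is bounded in $L^2(B)$. This gives the first inequality.

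Let $A\ne0$, and suppose that the first inequality fails along $(t_j,x_j,\ell_j)\to(t_0,x_0,0)$. Set
\[
y^j(x)=c_j\bigl(y(t_j,x_j+\ell_jx)-y(t_j,x_j)\bigr),
\]
with $c_j>0$ chosen so that $|y^j(B_1)|=1$. By (Q2), a subsequence is bounded in $H^1_\loc$ and converges locally uniformly to a homeomorphism. By \eqref{ytilde}, the $\bar\partial$ derivative of $y^j-\nu_0(y^j)^*$ tends to zero in $L^2_\loc$. These maps therefore converge strongly in $H^1_\loc$ to an injective entire function, which is affine. Thus $c_j\ell_jw(t_j,x_j+\ell_j\,\cdot)$ converges in $L^2(B_1)$ to a nonzero constant. Since $u-u_\ell=(w-w_\ell)/A$, this is a contradiction.

The first inequality gives $|u_{\ell/2}-u_\ell|\le\frac1{16}|w_\ell|$, and hence $2^{-1/8}|w_\ell|\le|w_{\ell/2}|\le2^{1/8}|w_\ell|$. For $\ell\in[\ell_*/2,\ell_*]$ we have $|u_\ell|\le C$, and $|w_\ell|\ge\frac12\fint_{B_\ell(x)}|w|\ge c$ by \eqref{unif}. Iteration gives the other two inequalities.
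\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s7}

We first turn $z$ into a strict subsolution. We then choose $\xi$ so that its mixing zone opens, and finally treat the stable equilibria.

\subsection{The strict subsolution}

\begin{proposition}\label{p:strict}
There is a strict subsolution with datum $\theta^\circ$ whose mixing zone $\Om$ agrees with $\{|\theta|<1\}$ up to a null set.
\end{proposition}

\begin{proof}
Let $\rho\in C_c^\infty(B_1)$ be a radial probability density, and let $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$. Let $G$ be the radial function, vanishing outside $B_1$, whose Laplacian is $\rho$ minus the Dirac mass. Then $G_\ell=G(\cdot/\ell)$ satisfies $|\nabla G_\ell(x)|\le C/|x|$. With convolutions in space, set
\[
\phi_\ell=G_\ell*\theta,\qquad g_\ell=\nabla^\perp\cdot(G_\ell*m).
\]
From \eqref{mIPM} we get
\begin{equation}\label{moll}
\partial_t\phi_\ell=-\nabla\cdot(G_\ell*m),\qquad\mathcal P(\phi_\ell,g_\ell)=\rho_\ell*z-z .
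\end{equation}

\emph{Step 1: one ball.}
Let $(t_0,x_0)$ be regular with $F_0=1-\theta_0^2>0$, and let $\delta$ be small in terms of $A,\theta_0,\zeta_0$. Shrink the neighborhood $U$ of Lemma~\ref{l:flat} so that $|\theta-\theta_0|+|F\zeta-F_0\zeta_0|\le\delta$ on each of its time slices. Summing over dyadic annuli, the last bound of that lemma gives
\begin{equation}\label{pot}
|\phi_\ell|+|\nabla\phi_\ell|+|\partial_t\phi_\ell|+|g_\ell|\le C\ell^{7/8}\qquad\text{in }U .
\end{equation}
Let $Q\Subset U$ be any open space-time ball centered at $(t_0,x_0)$. Take a partition of unity $\omega_j\in C_c^\infty(Q)$, $j\ge0$, adapted to dyadic shells, such that only consecutive supports meet and $\|\omega_j\|_{C^2}\le C4^j$. With $\ell_j=64^{-j}\ell_0$, define in $Q$
\begin{equation}\label{zbar}
\bar z=z+\sum_j\mathcal P(\omega_j\phi_{\ell_j},\omega_jg_{\ell_j})=\sum_j\omega_j\,\rho_{\ell_j}*z+\mathfrak r .
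\end{equation}
By \eqref{moll}, the remainder $\mathfrak r$ consists of the quantities in \eqref{pot} multiplied by first and second derivatives of the $\omega_j$.

Fix $(t,x)\in Q$. Let $j$ be the least index with $(t,x)\in\supp\omega_j$, and put $\ell=\ell_j$. If $\ell_0$ is small, then $\{t\}\times B_\ell(x)\subset U$ and
\begin{equation}\label{rem}
|\mathfrak r|(1+|u_\ell|)\le C4^j\ell^{3/4}\le C\ell_0^{1/2}\ell^{1/4}\le\delta\min\{|w_\ell|,\chi(x)\}.
\end{equation}
The last sum in \eqref{zbar} is the average of $z(t)$ against a probability density on $B_\ell(x)$. This density is at most $C\ell^{-2}$, with $C$ absolute. Regarding $u_\ell$ and $w_\ell$ as constants on this disc, we have
\[
m-\theta u_\ell+F_0\zeta_0w_\ell=(\theta-AF\zeta)(u-u_\ell)-(F\zeta-F_0\zeta_0)w_\ell .
\]
The left-hand side is affine in $z$. Hence Lemma~\ref{l:flat} and \eqref{rem} give, at $(t,x)$,
\[
|\bar\theta-\theta_0|\le2\delta,\qquad|\bar u-u_\ell|+|\bar m-\bar\theta u_\ell+F_0\zeta_0w_\ell|\le C\delta|w_\ell|,
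\]
again with $C$ absolute. Thus $\bar w=A\bar u+i\neq0$ and $|\bar m-\bar\theta\bar u+F_0\zeta_0\bar w|\le C\delta|\bar w|$. The condition on $(\theta,\zeta)$ in \eqref{O} is open, so $\bar z(t,x)\in\mathcal O$ for small $\delta$.

The component $\bar\theta$ only involves convolutions of $\theta$ with integrable kernels, so it is continuous in $Q$. The kernels $\nabla G_\ell$ lie in the dual of $L^{p_0}$. By \eqref{meyers} and Corollary~\ref{c:time}, $\bar z$ is continuous at every $(t,x)\in Q$ such that $t$ is a time of continuity. Finally, for small $\delta$ and $\ell_0$,
\begin{equation}\label{dom}
1-\bar\theta^2\le2(1-\theta^2),\qquad|\bar u|\le C\mathcal Mu+\chi\qquad\text{almost everywhere in }Q,
\end{equation}
where $\mathcal M$ is the spatial maximal function over radii at most $1$, and $C$ is absolute.

\emph{Step 2: covering.}
By Vitali's theorem, countably many disjoint balls $Q$ as above cover almost all of $\{|\theta|<1\}$. Let $\Om$ be their union. Define $\bar z$ by \eqref{zbar} in each ball, and put $\bar z=z$ elsewhere. Each term of the series in \eqref{zbar} solves \eqref{mIPM} and has compact support in $\{t>0\}$. The sum of the moduli of all these terms is at most $C(1+\mathcal Mz)$, so the series converges in $L^2_\loc([0,\infty)\times\R^2)$. Hence $\bar z$ solves \eqref{mIPM} with datum $\theta^\circ$. Condition (a) of Definition~\ref{d:sub} follows from \eqref{m}, and (b) follows from Step 1. Condition (c) follows from \eqref{dom}, \eqref{udecay} and $F\le2|\theta-\theta_\infty|$.
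\end{proof}

\subsection{Opening of the mixing zone}\label{s:open}

\begin{proposition}\label{p:open}
If $\theta^\circ$ is not a stable equilibrium, then $\xi$ and $\kappa$ can be chosen so that $\int F(t)\,dx\ge ct$ for almost every small $t$. If $\theta_\infty=\sgn x_2$, then $\int F(t)\,dx=\infty$ for almost every $t>0$.
\end{proposition}

\begin{proof}
Since $|\theta^\circ|=1$, the initial fields $w,E,y$ do not depend on $\xi$ or $\kappa$. In these initial coordinates, define
\[
\mathcal I(v)=\int\theta^\circ\,\nabla_y\cdot v\,dy,\qquad v\in C_c^\infty(\R^2;\R^2).
\]
Suppose that $\mathcal I(v)\ge0$ whenever $v_1\ge0$. By density and (Q1), this also holds for test fields that are smooth in $y$. Then $\partial_{y_2}\theta^\circ=0$ and $\partial_{y_1}\theta^\circ\le0$, so $\theta^\circ=\vartheta(y_1)$ with $\vartheta$ nonincreasing. Since $E=(1+A\theta^\circ)w$, we get $w=\nabla(H(y_1))$, where $H'=1/(1+A\vartheta)>0$. Thus $w$ is both curl-free and divergence-free, and \eqref{udecay} forces $w=i$. It follows that $y_1$ is an increasing function of $x_2$. So $\theta^\circ$ is a stable equilibrium, contrary to the hypothesis.

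Hence there is $v$ with $v_1\ge0$ and $\mathcal I(v)<0$. Let $\varphi$ be a cutoff equal to $1$ on $\supp v$. Choose $\tau>0$ so that $\mathcal I(v+(\tau\varphi,0))<0$, and set
\[
\xi=\lambda\bigl(v+(\tau,0)\bigr).
\]
For small $\lambda>0$, this field takes values in $\mathcal D$. We have $\mathcal S_\varphi[\theta^\circ]=-\frac23\mathcal I(\varphi\xi)>0$. Since $L$ does not depend on $\kappa$, we can fix $\kappa$ so small that the right-hand side of Proposition~\ref{p:limit}(c) is positive at $t=0$. It stays bounded below for small $t$, because $\theta(t)\to\theta^\circ$ in $L^1_\loc$ and $\mathcal S_\varphi$ is continuous on $\mathcal X_L$. As $\int\varphi F\ge0$, the first assertion follows.

Let $\theta_\infty=\sgn x_2$. Take $\varphi_R=\varphi(\cdot/R)$, where now $\varphi=1$ near the origin. By \eqref{chain}, \eqref{udecay} and $\theta(t)\in\mathcal X_L$,
\[
\mathcal S_{\varphi_R}[\theta(t)]=-\tfrac23\xi_\infty\int\sgn(x_2)\,\partial_2\varphi_R\,dx+o(R)=\tfrac43\xi_\infty R\int\varphi(x_1,0)\,dx_1+o(R),
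\]
uniformly for $t\in(j,j+1)$. Since $\xi_\infty>0$, we get $\int\varphi_RF(t)\,dx\ge cR(t-j)$ for large $R$ and almost every such $t$. Now let $R\to\infty$.
\end{proof}

\subsection{Stable equilibria}

\begin{proposition}\label{p:unique}
If $\theta^\circ$ is a stable equilibrium, every weak solution is $(\theta^\circ,0)$.
\end{proposition}

\begin{proof}
Fix $T$, and put $\vartheta=\theta-\theta^\circ$ and $\mu(R)=\sup_{t\le T}\int_{B_R}|\vartheta|$. It suffices to show that $\vartheta=0$, since Lemma~\ref{l:darcy} then gives $u=0$.

If $\theta^\circ$ is constant, $\vartheta$ has a sign. Testing the equation with a cutoff and using \eqref{rest} gives $\mu(R)\le CR^{-\gamma/2}\mu(2R)^{1/2}$. Starting from $\mu(R)\le CR^2$, finitely many iterations give a negative exponent. Hence $\mu=0$.

Otherwise we may assume that $\theta^\circ=-\sgn x_2$, so that $x_2\vartheta\ge0$. Consider the potential energy $\Pi(R)=\sup_{t\le T}\int_{B_R}x_2\vartheta$. Splitting the disc at a height $|x_2|=h$ and optimizing in $h$ gives $\mu(R)^2\le CR\,\Pi(R)$. Let $\varphi$ be a cutoff between $B_R$ and $B_{2R}$. Since $\theta^\circ\nabla(\varphi x_2)=-\nabla(\varphi|x_2|)$, testing with $\varphi x_2$ yields
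\begin{equation}\label{poten}
\int\varphi x_2\vartheta(t)\,dx=\int_0^t\!\!\int\bigl(\varphi\vartheta u_2+x_2\vartheta\,u\cdot\nabla\varphi\bigr)dx\,dt' .
\end{equation}
In particular $\Pi(R)\le CR^2$. We improve this bound by iteration.

Suppose that $\Pi(R)\le CR^{2d-1}$ for $R\geq1$, where $\frac12\le d\le\frac32$. Then $\mu(R)\le CR^d$. Lemma~\ref{l:darcy}, with $M=1+A\theta$ and $h=\vartheta i$, gives $\int_{B_R}|u|^2\le CR^d$. Apply the lemma again, now with $M=M_\infty$, $h=\vartheta(Au+i)$ and $q=8/7$. This gives $\int_{B_R}|u|^{8/7}\le CR^d$. Let $\psi$ be the stream function with mean zero on $B_{2R}$. By the Sobolev--Poincar\'e inequality, $\|\psi\|_{L^2(B_{2R})}\le CR^{1/4+7d/8}$. Testing Darcy's law with $\nabla^\perp(\varphi\psi)$, we find
\[
\int\varphi\vartheta u_2\le-\int\psi\,\bigl((1+A\theta)u+\vartheta i\bigr)\cdot\nabla^\perp\varphi\le CR^{11d/8-3/4}.
\]
The last term of \eqref{poten} is at most $CR^{-1}(R\,\Pi(2R))^{1/2}R^{d/2}\le CR^{3d/2-1}$, which is smaller. Thus the assumption holds with $d$ replaced by $\frac{11}{16}d+\frac18$. The fixed point of this map is $\frac25$. After finitely many steps $d<\frac12$, and then $\Pi=0$.
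\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
Part (i) is Proposition~\ref{p:unique}. For any other datum, choose $\xi$ and $\kappa$ as in Proposition~\ref{p:open}, and let $\theta$ be the global solution of \eqref{macro}. Proposition~\ref{p:strict} gives a strict subsolution with $|\Om(t)|\ge\int F(t)\,dx$ for almost every $t$. Parts (ii) and (iii) now follow from Proposition~\ref{p:open} and Theorem~\ref{thm:h}.\qed

\section{Elliptic and quasiconformal estimates}\label{s8}

\subsection{Darcy's law in the plane}
We call a field $u$ \emph{decaying} if $\fint_{B_R}|u|^2$ is bounded by a negative power of $R$ for large $R$. The next proof uses a large-scale regularity argument in the style of \cite{AL}.

\begin{lemma}\label{l:darcy}
Let $\theta\in\mathcal X_L$, and let $M$ satisfy \eqref{ell} and $|M-M_\infty|\le2|\theta-\theta_\infty|$. Let $0<\gamma<2$, and suppose that $\fint_{B_R}|h|^2\le(L/R)^\gamma$ for $R\ge L$. Then \eqref{darcy} has exactly one decaying solution, and
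\[
\fint_{B_R}|u|^2\le C(A,\alpha,\gamma)(L/R)^\gamma\qquad\text{for }R\ge L .
\]
If $h\in L^2$, then $\|u\|_2\le C(A)\|h\|_2$. If $M=M_\infty$, $1<q\le2$ and $\fint_{B_R}|h|^q\le R^{-\gamma}$ for $R\ge1$, then $\fint_{B_R}|u|^q\le CR^{-\gamma}$ for $R\ge1$.
\end{lemma}

\begin{proof}
First let $M=M_\infty$, with values $M_\pm$ on $\{\pm x_2>0\}$. For $x_2>0$, put $\psi_\pm(x)=\psi(x_1,\pm x_2)$. Consider the odd extension of $\psi_+-\psi_-$ and the even extension of $M_+\psi_++M_-\psi_-$. Each solves an equation $\Delta\Psi=\nabla\cdot h'$, where $|h'(x)|\le C(|h(x)|+|h(x^*)|)$. The $L^q$ bound follows from the Calder\'on--Zygmund inequality for $h'1_{B_{2R}}$, the kernel bound $C|x|^{-2}$ for the rest of $h'$, and Liouville's theorem. The same reflection shows that $\sup_{B_{R/2}}|u|^2\le C\fint_{B_R}|u|^2$ for solutions in $B_R$ with $h=0$.

For general $M$, rescale so that $L=1$. Let $u$ solve \eqref{darcy} in $B_R$ with $h=0$. Let $v$ solve the same system in $B_{R/2}$ with coefficient $M_\infty$ and the same boundary values of the stream function. By the energy estimate and \eqref{meyers},
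\[
\int_{B_{R/2}}|u-v|^2\le C\int_{B_{R/2}}|M-M_\infty|^2|u|^2\le o(1)\int_{B_R}|u|^2\qquad\text{as }R\to\infty,
\]
at a rate that depends only on $A$ and $\alpha$. Hence, for each $\tau\le\frac14$ and all large $R$, we have $\fint_{B_{\tau R}}|u|^2\le C\fint_{B_R}|u|^2$, with $C$ independent of $\tau$. Taking $\tau$ small and iterating, we obtain for every $\gamma'>0$
\begin{equation}\label{large}
\fint_{B_r}|u|^2\le C_{\gamma'}(R/r)^{\gamma'}\fint_{B_R}|u|^2,\qquad1\le r\le R .
\end{equation}
This proves uniqueness. The $L^2$ bound then follows from the Lax--Milgram lemma.

For existence, let $u_j\in L^2$ solve \eqref{darcy} with $h$ restricted to $B_{2^j}\setminus B_{2^{j-1}}$, or to $B_1$ when $j=0$. Then $\|u_j\|_2\le C2^{j(1-\gamma/2)}$. For $2^{j-1}\ge R$, estimate \eqref{large} with $\gamma'=\gamma/2$ gives
\[
\Bigl(\fint_{B_R}|u_j|^2\Bigr)^{1/2}\le C(2^j/R)^{\gamma/4}2^{-j\gamma/2}.
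\]
For the other $j$ we use the $L^2$ bound. Both sums are at most $CR^{-\gamma/2}$, so $u=\sum_ju_j$ is the required solution.
\end{proof}

\subsection{Dependence on the coordinates}

\begin{lemma}\label{l:lip}
If $y,\tilde y$ are $K$-quasiconformal maps of the plane, $J$ is the Jacobian of $y$, and $|\theta|\le1$, then
\[
\int\bigl|\mathcal K[\theta,\tilde y]-\mathcal K[\theta,y]\bigr|^2J\,dx\le C(K,s)\int|\nabla\tilde y-\nabla y|^2dx .
\]
\end{lemma}

\begin{proof}
By (Q1), we may assume that $y$ is the identity and that $\tilde y=\Phi$ is $K^2$-quasiconformal. Put $v(x)=\Phi(x)-x$. Decompose $k=\sum_rk_r$ over $r=1,\frac12,\frac14,\dots$, where $k_r$ is Lipschitz, vanishes outside $B_r$, and satisfies $|k_r|+r|\nabla k_r|\le Cr^{-1-s}$. The contribution of $k_r$ to the difference is
\[
d_r(x)=\int\bigl(k_r(\Phi(x)-\Phi(x'))J_\Phi(x')-k_r(x-x')\bigr)\theta(x')\,dx' .
\]
Let $H\ge1$ be the constant in (Q2) for $\Phi$. Set $B=B_{4Hr}(x)$ and
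\[
e_r(x)^2=\fint_B\bigl(|\nabla v(x')|^2+r^{-2}|v(x')-v(x)|^2\bigr)dx' .
\]
Then $\|e_r\|_2\le C\|\nabla v\|_2$. Since $\sum_rr^{1-s}<\infty$, it suffices to prove that $|d_r|\le Cr^{1-s}e_r$.

If $e_r(x)\ge\frac12$, this follows from $|d_r|\le2\|k_r\|_1$. Otherwise there is $x''\in B$ with $|x''-x|\ge2Hr$ and $|v(x'')-v(x)|\le r$. Thus $|\Phi(x'')-\Phi(x)|\ge Hr$. By (Q2), $|\Phi(x')-\Phi(x)|\ge r$ for every $x'\notin B$. The integrand therefore vanishes outside $B$, and
\[
|d_r(x)|\le Cr^{-1-s}\int_B\bigl(|J_\Phi-1|+r^{-1}|v(x')-v(x)|\bigr)dx'\le Cr^{1-s}(e_r+e_r^2)\le Cr^{1-s}e_r .\qedhere
\]
\end{proof}

\subsection{Area of the set of large distortion}
The exponent in the next lemma does not depend on $K$. This is what allows the whole range $|A|<1$ in \eqref{gain2}.

\begin{lemma}\label{l:dist}
Let $y$ be a $K$-quasiconformal map of the plane, $B$ a disc, and $S\subset B$ measurable. Suppose that the distortion of $y$ is at most $4/3$ almost everywhere in $B\setminus S$. Then, for $0<\tau<1$,
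\[
\frac{|S\cap(1-\tau)B|}{|B|}\le C(K)\,\tau^{-2K}\Bigl(\frac{|y(S)|}{|y(B)|}\Bigr)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $\mu=\bar\partial y/\partial y$. By the measurable Riemann mapping theorem \cite[Chapter 5]{AIM}, there are quasiconformal maps $g$ and $g_0$ of the plane with dilatations $\mu1_{\R^2\setminus S}$ and $\mu1_{B\setminus S}$, respectively.

The map $\Phi=g\circ y^{-1}$ is $K$-quasiconformal, and its dilatation vanishes outside $y(S)$. Normalize $g$ so that $\Phi(x)=x+O(1/|x|)$ at infinity. Then $\|\partial\Phi-1\|_2=\|\bar\partial\Phi\|_2$, and the Beltrami equation gives $\|\partial\Phi-1\|_2^2\le C|y(S)|$. Hence $|\Phi(\Sigma)|\le C|\Sigma|$ for every measurable $\Sigma\supset y(S)$. The same argument applies to $\Phi^{-1}$ and $g(S)$. Therefore
\begin{equation}\label{gy}
|g(S)|\le C|y(S)|,\qquad|y(B)|\le C|g(B)| .
\end{equation}

The map $\Psi=g\circ g_0^{-1}$ is conformal in $g_0(B)$. For $x\in(1-\tau)B$, Koebe's one-quarter theorem and (Q2) give
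\[
|\Psi'(g_0(x))|\ge\frac{\dist(g(x),\partial g(B))}{4\dist(g_0(x),\partial g_0(B))}\ge c\,\tau^K\Bigl(\frac{|g(B)|}{|g_0(B)|}\Bigr)^{1/2}.
\]
Let $S'=S\cap(1-\tau)B$. Since $g_0$ is $\frac43$-quasiconformal, (Q3) yields
\[
\frac{|g(S')|}{|g(B)|}\ge c\,\tau^{2K}\frac{|g_0(S')|}{|g_0(B)|}\ge c\,\tau^{2K}\Bigl(\frac{|S'|}{|B|}\Bigr)^{4/3}.
\]
Together with \eqref{gy}, this proves the lemma.
\end{proof}

\appendix
\section{Proof of the \texorpdfstring{$h$}{h}-principle}\label{sA}

We follow the Baire category scheme of \cite{DLS,Sz,Men}. For $|\theta|<1$, introduce the volume fractions $\lambda_\pm=(1\pm\theta)/2$ and the phase velocities $v_\pm=(u\pm m)/(2\lambda_\pm)$. The latter also appear, as maximizers, in \cite[Appendix A]{LM}. Then
\[
z=\lambda_+(1,v_+,v_+)+\lambda_-(-1,v_-,-v_-).
\]
With $d=v_+-v_-=2(m-\theta u)/F$, set
\[
D(v_+,v_-):=d\cdot\bigl((1+A)v_+-(1-A)v_-+2i\bigr)=(1-A\theta)|d|^2+2d\cdot w .
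\]
By \eqref{O}, $z\in\mathcal O$ if and only if $D<0$. Moreover,
\[
\mathcal E(z):=u\cdot f-m_2=\sum_\pm\lambda_\pm(1\pm A)|v_\pm|^2-\lambda_+\lambda_-D .
\]
We also have $\mathcal E=|u|^2+Au\cdot m-(m-\theta u)_2$. Hence, both on $\mathcal O$ and on the states with $|\theta|=1$ and $m=\theta u$,
\begin{equation}\label{coer}
(1-|A|)\max\{|u|^2,|m|^2\}\le\mathcal E(z)\le C(|u|^2+F).
\end{equation}

\begin{lemma}\label{l:seg}
For every $z\in\mathcal O$ there is $\hat z$ with $\hat\theta=F/8$, $\hat u\cdot\hat f=0$ and $z+[-1,1]\hat z\subset\mathcal O$.
\end{lemma}

\begin{proof}
The set $\{v:D(v,v_-)<0\}$ is an open disc that contains $v_+$. Let $v'$ be a point of its boundary closest to $v_+$. The state $z'=(1,v',v')-(-1,v_-,-v_-)$ satisfies $u'\cdot f'=D(v',v_-)=0$. The phase velocities of $z+\tau z'$ are
\[
v'+\frac{\lambda_+}{\lambda_++\tau}(v_+-v')\qquad\text{and}\qquad v_- .
\]
The first lies in the disc when $\tau>-\lambda_+/2$. So $z+\tau z'\in\mathcal O$ for $-\lambda_+/2<\tau<\lambda_-$. Take $\hat z=\frac14\lambda_+\lambda_-z'$.
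\end{proof}

Given such a $\hat z$, choose a unit vector $e$ with $\hat u\cdot e=0$ and $\hat f\cdot e^\perp=0$. Put $\Theta=e\cdot(x-t\hat m/\hat\theta)$. For a space-time cutoff $\omega$, let
\[
\phi=-n^{-2}\hat\theta\,\omega\cos(n\Theta),\qquad g=n^{-1}(\hat m\cdot e^\perp)\,\omega\sin(n\Theta).
\]
Substitution in \eqref{P} gives the localized plane wave
\begin{equation}\label{wave}
\mathcal P(\phi,g)=\hat z\,\omega\cos(n\Theta)+O(1/n).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
Let $\varphi_j$ be a cutoff between $B_{2^j}$ and $B_{2^{j+1}}$, for $j\geq0$. Let $X_0$ be the set of solutions $z\in\bar z+C_c^\infty(\Om;\R^5)$ of \eqref{mIPM} that take values in $\mathcal O$ on $\Om$ and satisfy
\begin{equation}\label{budget}
\sup_j\ \esssup_{t>0}\int\varphi_j\bigl(\mathcal E(z)-\mathcal E(\bar z)\bigr)dx<1 .
\end{equation}
By \eqref{coer}, both $u$ and $m$ satisfy \eqref{rest} uniformly on $X_0$. The weak closure $X$ of $X_0$ in $L^2_\loc([0,\infty)\times\R^2)$ is therefore compact and metrizable. Its elements solve \eqref{mIPM} with datum $\theta^\circ$ and satisfy \eqref{rest}. By the equation, convergence in $X$ implies weak-$*$ convergence of $\theta(t)$, locally uniformly in $t$.

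\emph{Step 1: perturbation.}
Let $z\in X_0$, and let $U\subset\Om$ be bounded and open. We claim that there are $z_n\in X_0$ such that
\begin{equation}\label{pert}
z_n\to z\ \text{ in }X,\qquad\liminf_{n\to\infty}\int_U|\theta_n-\theta|^2\ge c\int_U(1-\theta^2)^2,
\end{equation}
where $c>0$ is absolute. At each point of $U$ where $z$ is continuous, take $\hat z$ from Lemma~\ref{l:seg}. On every small ball around this point, $z+[-1,1]\hat z$ stays in a compact subset of $\mathcal O$, and $\hat\theta\ge(1-\theta^2)/16$. By Vitali's theorem, finitely many disjoint such balls carry half of the integral on the right of \eqref{pert}. In each of them add the wave \eqref{wave}, with $\omega=1$ on half of the ball. For large $n$, the result $z_n=z+\tilde z$ takes values in $\mathcal O$ on $\Om$, and \eqref{pert} holds.

It remains to check \eqref{budget}. By \eqref{P}, $\tilde u=\nabla^\perp\tilde\psi$ and $\tilde f=\nabla\tilde p$, where $\tilde\psi$ and $\tilde p$ are $O(1/n)$ and have fixed compact support. Integrating by parts,
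\[
\int\varphi_j\bigl(\mathcal E(z_n)-\mathcal E(z)\bigr)=-\int\tilde\psi\,(f+\tilde f)\cdot\nabla^\perp\varphi_j-\int\tilde p\,u\cdot\nabla\varphi_j-\int\varphi_j\tilde m_2=O(1/n),
\]
uniformly in $j$ and $t$. This proves the claim.

\emph{Step 2: Baire category.}
The identity from $X$ to $L^2_\loc$ with the strong topology is a pointwise limit of continuous maps, namely mollifications. Its points of continuity therefore form a residual set. Let $z$ be such a point, and approximate it by elements of $X_0$. These converge strongly, and so does a diagonal sequence of their perturbations. By \eqref{pert}, $|\theta|=1$ almost everywhere. The bound $|m-\theta u|\le CF(1+|u|)$ passes to the strong limit, so $m=\theta u$. Thus $(\theta,u)$ is a weak solution.

Let $I\times\overline B\subset\Om$ be a closed cylinder with rational parameters. The condition $\max_{t\in I}|\fint_B\theta(t)|<1$ defines an open subset of $X$ that contains $X_0$. Intersecting these countably many sets, we see that the weak solutions that mix in $\Om$ are residual in $X$.

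An isolated point of $X$ would belong to $X_0$, which is impossible by \eqref{pert} because $\Om\ne\varnothing$. Hence every residual subset of $X$ is uncountable.
\end{proof}

\end{document}
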